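\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ball}{\operatorname{Ball}}
\newcommand{\vol}{\operatorname{vol}}

\title{Minimum Planarization: Short Separators, Almost-Embeddings, and a Near-Logarithmic Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \textsc{Minimum Planarization} we are given an $n$-vertex graph and want to make it planar by deleting as few vertices as possible.
We give a randomized polynomial-time $\OO(\log n\log\log n)$-approximation algorithm for this problem.
It allows arbitrary weights, and it also applies to edge deletion.
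Previously, a polylogarithmic ratio was known only in quasipolynomial time [Kawarabayashi and Sidiropoulos, FOCS 2017] or for graphs of bounded degree [Kawarabayashi and Sidiropoulos, STOC 2019], in both cases without weights.

The guarantee holds against the natural linear program.
In particular, if the maximum fractional packing of non-planar subgraphs in an unweighted graph has value $k$, then the graph can be made planar by deleting $\OO(k\log k\log\log k)$ vertices.
This is optimal up to the factor $\log\log k$.
\end{abstract}

\section{Introduction}
A set $X$ of vertices of a graph $G$ is \emph{planarizing} if $G-X$ is planar.
Finding a smallest planarizing set is NP-hard~\cite{LY80}.
The problem is well understood when the optimum $\mathrm{OPT}$ is small, since it can be solved in time $2^{\OO(\mathrm{OPT}\log \mathrm{OPT})}n$~\cite{JLS14}.
Much less is known about approximating it.

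Planarization is the most basic problem of hitting minors in which all of the forbidden minors are non-planar.
If one of the forbidden minors is planar, then deleting a solution leaves a graph of bounded treewidth.
This leads to a constant-factor approximation without weights~\cite{FLMS12} and a polylogarithmic one with weights~\cite{ALMSZ20}.
Planar graphs have unbounded treewidth, so these methods do not apply to planarization.

Chekuri and Sidiropoulos~\cite{CS13} found planarizing sets of size polynomial in $\mathrm{OPT}$ and $\log n$ in graphs of bounded degree.
For general graphs, Kawarabayashi and Sidiropoulos~\cite{KS17} obtained the ratio $\log^{\OO(1)}n$ in time $n^{\OO(\log n/\log\log n)}$, and the ratio $\OO(n^{\varepsilon})$ in time $n^{\OO(1/\varepsilon)}$.
They later obtained the ratio $\OO(\log^{3.5}n)$ in polynomial time for graphs of bounded degree~\cite{KS19}.
Jansen and W{\l}odarczyk~\cite{JW22} gave an approximate kernel, which replaces $n$ by $\mathrm{OPT}$ in the ratios of~\cite{KS17}.
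As far as we know, it has remained open whether a polylogarithmic ratio can be achieved in polynomial time on general graphs.

Our first main result answers this question, even with weights.
Let $w$ be a non-negative weight function on $V(G)$.
A \emph{fractional packing} assigns non-negative values to non-planar subgraphs of $G$, so that the subgraphs containing any vertex $v$ have total value at most $w(v)$.
Its \emph{value} is the sum of all the assigned values.
A planarizing set meets every non-planar subgraph, so its weight is at least the value of any fractional packing.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given an $n$-vertex graph with non-negative rational vertex weights $w$, runs in expected polynomial time and outputs a planarizing set $X$ and a fractional packing of some value $\nu$ such that $w(X)\le \OO(\log n\log\log n)\cdot\nu$.
\end{theorem}

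Weights allow us to simulate edge deletion with no assumption on the degrees.

\begin{corollary}\label{cor:edge}
The problem of making a graph planar by deleting a set of edges of minimum weight has an $\OO(\log n\log\log n)$-approximation algorithm that runs in expected polynomial time.
\end{corollary}

Our second main result is structural.
For unit weights, let $\tau(G)$ be the minimum size of a planarizing set and $\nu^*(G)$ the maximum value of a fractional packing.
No function of the maximum number of \emph{disjoint} non-planar subgraphs bounds $\tau(G)$, as large projective grids show (see~\cite{RS86}).
The half-integral Erd\H{o}s--P\'osa theorem of Liu~\cite{Liu22} implies that some function of $\nu^*(G)$ does.
We determine this function up to a doubly logarithmic factor.
Write
\[\alpha(t)=\log(t+4)\cdot\log\log(t+4).\]

\begin{theorem}\label{thm:gap}
Every graph $G$ satisfies $\tau(G)\le \OO(\nu^*(G)\cdot\alpha(\nu^*(G)))$, and a planarizing set of this size can be found in expected polynomial time.
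There are graphs with arbitrarily large $\nu^*(G)$ for which $\tau(G)\ge\Omega(\nu^*(G)\log\nu^*(G))$.
\end{theorem}

In particular, the ratio for unweighted graphs is $\OO(\log \mathrm{OPT}\log\log \mathrm{OPT})$.

One step of our proof uses a notion from the separator theorem of Korhonen and Lokshtanov~\cite{KL24} for induced-minor-free graphs.
Their algorithm returns either a separator or a model of a forbidden graph.
Its central device is the \emph{induced almost-embedding}, a model in which only the paths of non-incident edges have to stay apart.
Their method has since been extended to fat minors~\cite{BLPP26}.
We apply almost-embeddings to a dense auxiliary graph, which records the parts of $G$ that cannot be drawn on the same side of a cycle.
If this graph could not be cut cheaply into pieces of small diameter, we would obtain an almost-embedding that is topologically impossible.
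We work with vertex lengths rather than the flows of~\cite{KL24}, so we do not need their application of the local lemma.

Several other known ideas enter the proof.
Recursing on a separator that consists of a cheap part and a structured part, and then rounding a linear program around the structured part, was done for other deletion problems in~\cite{ALMSZ20}.
Our search for the structured part is modeled on the separator algorithms of Alon, Seymour, and Thomas~\cite{AST90} and of Plotkin, Rao, and Smith~\cite{PRS94}.
The cheap part comes from Seymour's region growing~\cite{Sey95,ENRS00}.
Cutting along random distance levels is due to Klein, Plotkin, and Rao~\cite{KPR93}; see~\cite{Lee17,DRSW26} for decompositions of intersection graphs and~\cite{FP23} for the coarse structure of graphs without a fat theta.
Our marking step is a Whitney-type decomposition like those used for extension problems~\cite{CKR05,LN05}.

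\paragraph{Organization.}
Section~\ref{sec:overview} sketches the proofs, and Section~\ref{sec:prelims} collects definitions and known results.
Section~\ref{sec:sep} shows how to split a graph along a short subgraph, and Section~\ref{sec:glue} shows how to glue planar pieces back together.
Section~\ref{sec:alg} combines the two and proves the results stated above.
Section~\ref{sec:concl} lists open problems.

\section{Overview}\label{sec:overview}
The dual of fractional packing assigns a length $x(v)\ge0$ to every vertex so that every non-planar subgraph has length at least $1$.
Our main task is to round such an $x$ to a planarizing set of weight not much more than the \emph{volume} $\sum_v w(v)x(v)$.
We never test whether $x$ is feasible.
Whenever the rounding fails, it returns a non-planar subgraph of length less than $1$, and this subgraph is used to update $x$.
In this overview we assume that all short subgraphs are planar.

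\subsection{Overview of the separator theorem}
We find a short cycle or theta $F$ such that no ball of small radius in $G-F$ holds more than half of the volume.
Suppose that we have a short cycle and that such a heavy ball still exists.
We route a short path near the ball between two vertices of the cycle, which gives a theta.
If a heavy ball remains, it cannot be close to all three branches, since this would give a short $K_{3,3}$ minor.
We drop a branch that it is not close to and repeat.
When no heavy ball is left, region growing cuts $G-F$ into pieces of at most half the volume.

The vertices of $F$ may be very expensive, so we do not delete them.
We planarize each piece recursively, together with the cycle of $F$ to which it attaches.

\subsection{Overview of gluing}
After the recursion we have a cycle $Z$ such that each component of $G-Z$ is planar together with $Z$.
It remains to distribute the components between the two sides of $Z$, cutting some of them if necessary.
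Two components conflict if their neighborhoods on $Z$ overlap.

A conflict is a property of whole components, while our lengths belong to single vertices.
We bridge this gap by marking vertices at random and letting each marked vertex represent the vertices of $Z$ that are close to it.
Every conflict between connected sets is then witnessed by two marked vertices, and the expected lengths grow by only a constant factor.
The conflict graph of the marked vertices is essentially an intersection graph of polygons inscribed in a circle, and such a graph has no induced almost-embedding of $K_{2,3}$.
It follows that one round of cutting along random distance levels leaves pieces of small diameter.
If the sides cannot be chosen consistently in such a piece, we get a short non-planar subgraph.
Thus gluing costs only a constant times the volume.

\subsection{Overview of the approximation algorithm}
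The recursion has logarithmic depth.
The cost of region growing telescopes over the levels, with a loss of $\log\log n$.
One difficulty remains: a subproblem inherits undeletable vertices from all earlier levels, and their total length must stay below a constant.
We therefore use three kinds of levels in turn.
The first halves the volume, the second halves the inherited length inside the piece, and the third shortens the cycle to which the piece attaches.

\section{Preliminaries}\label{sec:prelims}
Graphs are finite and simple, and $\log$ has base $2$.
For a function $f$ on vertices and a vertex set or subgraph $U$, we write $f(U)$ for the sum of $f$ over its vertices.
For a subgraph $F$ disjoint from $U$, the set of vertices of $F$ with a neighbor in $U$ is $N_F(U)$.

\subsection{Lengths and frames}
Let $H$ be a graph with non-negative vertex lengths $x$.
The distance $d_H(u,v)$ is the minimum length of a $u$--$v$ path, counting both ends.
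Thus $d_H(v,v)=x(v)$, and the triangle inequality holds.
Let $\Ball_H(c,s)=\{v: d_H(c,v)\le s\}$.
Throughout the paper we fix
\[\delta=1/1000\qquad\text{and}\qquad r=\delta/8.\]
A non-empty set $B\subseteq V(H)$ is \emph{compact} if $d_{H[B]}(u,v)\le\delta$ for all $u,v\in B$.
An \emph{obstruction} is a non-planar subgraph of length at most $1/2$.
Several of our algorithms output either an obstruction or a vertex set.
In bounds on probabilities, the set is regarded as empty when an obstruction is output.

A \emph{theta} is the union of three internally disjoint paths, its \emph{branches}, between two distinct vertices.
A \emph{small clique} is a complete graph with zero, one, or two vertices.
A \emph{frame} is a subgraph that is a small clique, a cycle, or a theta.
A \emph{rim} of a frame $F$ is a subgraph of $F$ that is a small clique or a cycle.

We call a graph \emph{subdivided} if each edge has an end of degree at most $2$.
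This property passes to subgraphs.
In a subdivided graph every frame is an induced subgraph, because a cycle or theta that contains a vertex of degree $2$ contains both of its edges.

\subsection{Planarity}
Gluing planar graphs along a common small clique preserves planarity.
If $F$ is a theta and a connected subgraph disjoint from $F$ has a neighbor in the interior of every branch, then together they contain $K_{3,3}$ as a minor.
We also use the following form of the non-planarity of $K_{3,3}$.

\begin{proposition}[\cite{Han34,Tut70}]\label{pro:k33}
If the vertices of $K_{3,3}$ are mapped to points of the plane and its edges to polygonal curves between the corresponding points, then the curves of some two non-incident edges intersect.
\end{proposition}

Let $Z$ be a cycle.
Two sets $A,A'\subseteq V(Z)$ \emph{overlap} if $|A\cap A'|\ge3$, or if there are four distinct vertices $a,a',b,b'$ in this cyclic order with $a,b\in A$ and $a',b'\in A'$.
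Overlapping is preserved by taking supersets, and it is always witnessed by at most three vertices from each set.
The following criterion is classical.

\begin{proposition}[\cite{AP61}; see also \cite{BM08}]\label{pro:bridges}
Let $Z$ be an induced cycle of a graph $J$.
\begin{enumerate}
\item If $K$ and $K'$ are disjoint connected subgraphs of $J-Z$ and $N_Z(K)$ overlaps $N_Z(K')$, then every planar drawing of $J$ has $K$ and $K'$ on different sides of $Z$.
\item Suppose that $J[V(Z)\cup V(K)]$ is planar for every component $K$ of $J-Z$. If the components can be $2$-colored so that components with overlapping neighborhoods on $Z$ get different colors, then $J$ is planar.
\end{enumerate}
\end{proposition}

A set $A'\subseteq V(Z)$ with at least two vertices divides $Z$ into $|A'|$ paths, which we call its \emph{segments}.
A segment includes both of its ends.

\begin{lemma}\label{lem:union}
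Let $A,A_1,A_2,A'\subseteq V(Z)$ each have at least two vertices.
The set $A$ does not overlap $A'$ if and only if $A$ lies in a segment of $A'$.
Consequently, if $|A_1\cap A_2|\ge3$ and neither $A_1$ nor $A_2$ overlaps $A'$, then $A_1\cup A_2$ does not overlap $A'$.
\end{lemma}
\begin{proof}
A subset of a segment clearly does not overlap $A'$.
Conversely, suppose that $A$ does not overlap $A'$.
If some $a\in A$ is not in $A'$, then $a$ is interior to a segment, and a vertex of $A$ outside this segment would give four alternating vertices.
Otherwise $A$ consists of two vertices of $A'$, and they must be consecutive in $A'$.
The last statement holds because distinct segments share at most two vertices.
\end{proof}

\subsection{Random decompositions of planar graphs}
\begin{proposition}[\cite{KPR93}; see also \cite{AGGNT19}]\label{pro:kpr}
Given a planar graph with non-negative edge lengths and $\Delta>0$, one can sample in polynomial time a partition of its vertices with the following properties.
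Any two vertices in one part are at distance at most $\Delta$ in the graph.
For every vertex $v$ and $s\ge0$, the probability that the vertices within distance $s$ of $v$ are not all in one part is $\OO(s/\Delta)$.
\end{proposition}

We need a version for vertex lengths.

\begin{lemma}\label{lem:kpr}
Given a planar graph $B$ with vertex lengths $x$ and $\Delta>0$, one can sample in polynomial time a set $S$ such that $\Pr[v\in S]=\OO(x(v)/\Delta)$ for all $v$, and $d_B(u,v)\le\Delta$ whenever $u$ and $v$ are in the same component of $B-S$.
\end{lemma}
\begin{proof}
Subdivide every edge $uv$ by a vertex at distance $x(u)/2$ from $u$ and $x(v)/2$ from $v$.
Apply Proposition~\ref{pro:kpr} with $\Delta/2$.
Put $v$ in $S$ if $x(v)>\Delta/2$, or if the vertices within distance $x(v)/2$ of $v$ are not all in one part.
Adjacent vertices of $B-S$ lie in the part of the vertex that subdivides their edge.
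Hence $u$ and $v$ in one component of $B-S$ satisfy $d_B(u,v)\le\Delta/2+(x(u)+x(v))/2\le\Delta$.
\end{proof}

\section{Separator Theorem}\label{sec:sep}
In this section $H$ is a graph with vertex lengths $x$.
We first show how to extend a cycle to a theta.
We then repeat this step to find a short frame that destroys all heavy balls, and finally cut the rest of the graph into balls.

\subsection{Adding an ear}
\begin{lemma}\label{lem:ear}
Let $Z$ be a cycle of $H$ with $x(Z)\le9\delta$, let $B$ be a compact set disjoint from $Z$ with $|N_Z(B)|\ge2$, and let $\lambda$ be a non-negative function on $V(Z)$.
In polynomial time one can find a path $R$ between distinct vertices $a,b$ of $Z$, whose interior is a non-empty subset of $B$ of length at most $\delta$, with the following property.
Given any compact set $B'\subseteq B\setminus V(R)$, one can find in polynomial time either an obstruction or an $a$--$b$ path $Q\subseteq Z$ such that
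\[\lambda(Q-\{a,b\})\le\tfrac23\lambda(Z)\qquad\text{and}\qquad N_{Z\cup R}(B')\subseteq V(Q\cup R).\]
\end{lemma}
\begin{proof}
An \emph{arc} is a path in $Z$ between two distinct vertices of $N_Z(B)$.
Call it \emph{long} if its interior has $\lambda$-value more than $\frac23\lambda(Z)$.
At most one of the two arcs between a given pair is long.

We first find distinct $a,b\in N_Z(B)$ such that no long $a$--$b$ arc has a vertex of $N_Z(B)$ in its interior.
If there is no long arc, any pair works.
Otherwise take an inclusion-minimal long arc $L$, with ends $s$ and $t$.
If its interior avoids $N_Z(B)$, the pair $s,t$ works.
So let $c\in N_Z(B)$ be interior to $L$, and assume by symmetry that the interior of $L[s,c]$ has $\lambda$-value at least that of the interior of $L[c,t]$.
The arc $L[s,c]$ is not long, by minimality.
The other $s$--$c$ arc is not long because $\lambda(L[s,c]-s)>\frac13\lambda(Z)$.
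Hence the pair $s,c$ works.

Obtain $R$ from a shortest path in $H[B]$ between a neighbor of $a$ and a neighbor of $b$.
Now let $B'$ be given.
Suppose that $B'$ has neighbors in the interiors of both $a$--$b$ arcs.
Take a path in $H[B']$ of length at most $\delta$ that has such neighbors.
As $B$ is compact, we can join this path to a neighbor of the interior of $R$ by a path in $H[B]-R$ of length at most $\delta$.
Together with the theta $Z\cup R$, this gives a non-planar subgraph of length at most $12\delta$, which is an obstruction.

If $B'$ has a neighbor in the interior of exactly one of the two arcs, let $Q$ be that arc.
It is not long, by the choice of $a$ and $b$.
If $B'$ has a neighbor in neither interior, let $Q$ be either arc that is not long.
\end{proof}

\subsection{Finding a frame}
Let $\mu$ be a non-negative function on $V(H)$, and call a set $U$ \emph{heavy} if $\mu(U)>\mu(H)/2$.
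Any two heavy sets intersect.
For a subgraph $F$, a \emph{center} for $F$ is a vertex $c$ of $H-F$ such that $\Ball_{H-F}(c,r)$ is heavy.
Let $B(F)$ be the union of the sets $\Ball_{H-F}(c,3r)$ over all centers $c$.
It is empty exactly when there is no center.

\begin{lemma}\label{lem:core}
Let $F$ and $F'$ be subgraphs of $H$.
\begin{enumerate}
\item If $B(F)\ne\emptyset$, then $B(F)$ is compact.
\item If $V(F)\subseteq V(F')$, then $B(F')\subseteq B(F)\setminus V(F')$.
\item If $B(F)\neq\emptyset$ and $N_F(B(F))\subseteq V(F')\subseteq V(F)$, then $B(F')=B(F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The balls of radius $r$ around two centers intersect.
Hence any two vertices of $B(F)$ are joined inside $B(F)$ by a path of length at most $3r+2r+3r=\delta$.
The second statement holds because deleting vertices can only shrink balls.

For the third statement, let $c$ be a center for $F$.
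A path of length at most $3r$ from $c$ in $H-F'$ avoids $F$, since its first vertex in $F$ would belong to $N_F(B(F))$.
So the balls of radius at most $3r$ around $c$ are the same in $H-F$ and $H-F'$.
It remains to show that every center $c'$ for $F'$ is a center for $F$.
The heavy set $\Ball_{H-F'}(c',r)$ meets $\Ball_{H-F'}(c,r)$.
It therefore lies in $\Ball_{H-F'}(c,3r)$ and avoids $F$.
Hence it equals $\Ball_{H-F}(c',r)$.
\end{proof}

\begin{theorem}\label{thm:frame}
There is a polynomial-time algorithm that, given $H$, $x$, and $\mu$, outputs either an obstruction or a frame $F$ with $x(F)\le10\delta$ such that no ball of radius $r$ in $H-F$ is heavy.
\end{theorem}
\begin{proof}
We maintain a small clique or cycle $Z$ with $x(Z)\le9\delta$ in which every vertex has length at most $\delta$.
Initially $Z$ is empty.
If $B(Z)=\emptyset$, we output $Z$.
Otherwise $B(Z)$ is compact, so each of its vertices has length at most $\delta$.
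Let $A=N_Z(B(Z))$.
We replace $Z$ by a subgraph $Z'$ as follows.

If $|A|\le1$, choose $b\in B(Z)$, adjacent to the vertex of $A$ if there is one.
Let $Z'$ be the small clique on $A\cup\{b\}$.
By the third and second parts of Lemma~\ref{lem:core}, we have $B(Z')\subseteq B(Z)\setminus\{b\}$.

If $Z$ is an edge and $|A|=2$, close it to a cycle $Z'$ by a path in $B(Z)$ of length at most $\delta$.
Then $x(Z')\le3\delta$ and $B(Z')\subsetneq B(Z)$.

In the remaining case $Z$ is a cycle and $|A|\ge2$.
Apply Lemma~\ref{lem:ear} with $B=B(Z)$ and $\lambda=x$, and let $F=Z\cup R$.
This is a theta of length at most $10\delta$.
If $B(F)=\emptyset$, we output $F$.
Otherwise $B(F)$ is a compact subset of $B(Z)\setminus V(R)$.
The lemma then gives an obstruction, which we output, or a cycle $Z'=Q\cup R$ that contains $N_F(B(F))$.
We have $x(Z')\le\frac23\cdot9\delta+2\delta+\delta=9\delta$ and $B(Z')=B(F)\subsetneq B(Z)$.

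The set $B(Z)$ shrinks in every iteration, so there are at most $|V(H)|$ replacements.
\end{proof}

\subsection{Cutting the rest into balls}
Let $w$ be a weight function, and let $\vol(U)=\sum_{v\in U}w(v)x(v)$.
The next lemma is the region growing argument of~\cite{Sey95,ENRS00}, adapted to vertex lengths.
For $W\ge1/2$, put $\kappa(W)=\frac2r\ln\ln(2eW/r)$.

\begin{lemma}\label{lem:grow}
Let $J$ be a graph with lengths $x$ and weights $w\ge1$, and let $W\ge\max(\vol(J),1/2)$.
In polynomial time one can partition $V(J)$ into possibly empty sets $U_1,S_1,\dots,U_k,S_k$ such that
\begin{enumerate}
\item there are no edges between $U_i$ and $U_j$ for $i\neq j$,
\item every non-empty $U_i$ is compact and lies in a ball of radius $r$ in $J$,
\item all vertices of the sets $S_i$ have positive length, and
\item if $S_i\ne\emptyset$, then $v_i=\vol(U_i\cup S_i)$ satisfies $v_i\ge r/2$ and $w(S_i)\le\kappa(W)\,v_i\ln(eW/v_i)$.
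\end{enumerate}
\end{lemma}
\begin{proof}
We find one pair of sets, delete it, and repeat on the remaining graph.
Choose a vertex $c$, and let $f(u)$ be the distance from $c$ to $u$ in the current graph.
For $t\in[0,r]$, let
\[U(t)=\{u:f(u)\le t\}\qquad\text{and}\qquad S(t)=\{u:f(u)-x(u)\le t<f(u)\}.\]
The set $U(t)\cup S(t)$ contains $c$ and all neighbors of $U(t)$.
Every choice of $t$ gives the first three properties, so we are done if some $S(t)$ is empty.

Otherwise $w(S(t))\ge1$ for all $t$.
Let $v(t)=\int_0^t w(S(s))\,ds$, so that $t\le v(t)\le\vol(U(t)\cup S(t))\le W$.
On $[r/2,r]$, the function $\ln\ln(eW/v(t))$ takes values between $0$ and $\ln\ln(2eW/r)$.
At all but finitely many points its derivative is $-w(S(t))/(v(t)\ln(eW/v(t)))$.
Hence some $t\in[r/2,r]$ satisfies $w(S(t))\le\kappa(W)v(t)\ln(eW/v(t))$.
The function $s\ln(eW/s)$ is increasing on $(0,W]$, so the fourth property follows.
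There are only linearly many distinct pairs $(U(t),S(t))$, and we can try them all.
\end{proof}

\section{Gluing along a Frame}\label{sec:glue}
In this section we show that planar pieces attached to a frame can be combined by deleting every vertex $v$ with probability $\OO(x(v))$.
We first decompose overlap graphs, then build an overlap graph that represents the pieces, and finally use it to assign the pieces to sides.

\subsection{Induced almost-embeddings in overlap graphs}
Following~\cite{KL24}, an \emph{induced almost-embedding} of a graph $M$ in a graph $\Gamma$ maps the vertices of $M$ to vertices of $\Gamma$, and every edge of $M$ to a path between the images of its ends.
The paths of non-incident edges must be disjoint and have no edges between them.
Nothing is required of the paths of incident edges.

Let $Z$ be a cycle, and consider a finite set of \emph{nodes}, where each node $p$ has a set $A(p)\subseteq V(Z)$ of size at least two.
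In the \emph{overlap graph} $\Gamma$, two distinct nodes are adjacent if their sets overlap.

Place $V(Z)$ on a circle in its cyclic order.
The \emph{region} of $p$ is the relative interior of the convex hull of $A(p)$.
It is an open chord or an open polygon inside the circle.
Let $\Gamma^+$ be the intersection graph of the regions.

\begin{lemma}\label{lem:almost}
Every edge of $\Gamma$ is an edge of $\Gamma^+$, and every other edge $pq$ of $\Gamma^+$ satisfies $A(p)=A(q)$.
Moreover, there is no induced almost-embedding of $K_{2,3}$ in $\Gamma^+$.
\end{lemma}
\begin{proof}
If the regions of $p$ and $q$ are disjoint, then some line has $A(p)$ and $A(q)$ in opposite closed half-planes.
Three common vertices would all lie on this line, and so would two crossing chords, one from each set.
Both are impossible, so the sets do not overlap.
Conversely, suppose that the sets do not overlap.
By Lemma~\ref{lem:union}, $A(p)$ lies in a segment of $A(q)$, say with ends $a$ and $b$.
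The line through $a$ and $b$ has the two sets in opposite closed half-planes.
Each region lies in its open half-plane unless its set is $\{a,b\}$.
So the regions meet only if $A(p)=A(q)=\{a,b\}$.

Now suppose that $K_{2,3}$ has an induced almost-embedding that maps its sides to $s,t$ and $m_1,m_2,m_3$.
Choose a point in the region of each of these five nodes.
Each of the six paths gives a polygonal curve between the points of its ends, drawn within the regions of its nodes.
The curves of non-incident edges are disjoint.

Add a point $z$ outside the circle.
Join the point of $m_i$ to $z$ by going straight to a vertex of $A(m_i)$ and then continuing outside the circle.
Inside the circle, this curve stays in the region of $m_i$.
For $j\ne i$ it avoids the $s$--$m_j$ curve, because $m_i$ is on the $t$--$m_i$ path.
By symmetry it also avoids the $t$--$m_j$ curve.
We have drawn $K_{3,3}$ with non-incident edges disjoint, contradicting Proposition~\ref{pro:k33}.
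\end{proof}

\begin{lemma}\label{lem:chop}
Given an overlap graph $\Gamma$ with node lengths $y$ and $\Delta>0$, one can sample in polynomial time a set $D$ of nodes such that $\Pr[p\in D]\le y(p)/\Delta$ for all $p$, and $d_\Gamma(p,q)\le40\Delta$ whenever $p$ and $q$ are in the same component of $\Gamma-D$.
\end{lemma}
\begin{proof}
Put all nodes of length more than $\Delta$ in $D$.
We treat each component of the remaining graph separately, and write $d$ for the distance in that component.
Say that two of its nodes \emph{touch} if they are equal or adjacent in $\Gamma^+$.
By Lemma~\ref{lem:almost}, touching nodes are equal, are adjacent in $\Gamma$, or have the same neighbors in $\Gamma$.
In all cases their distance is at most $3\Delta$.

Choose a root $o$, let $f(p)=d(o,p)$, and pick $\theta\in[0,\Delta)$ uniformly at random.
Add $p$ to $D$ if the interval $[f(p)-y(p),f(p))$ contains a point of $\theta+\Delta\mathbb Z$.
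This has probability $y(p)/\Delta$.
Let $Q$ be a component of what remains.
The closed intervals $[f(p)-y(p),f(p)]$ of adjacent nodes intersect, so there is a number $g$ with $g<f(q)\le g+\Delta$ for all $q\in Q$.

Suppose that $q_1,q_3\in Q$ have $d(q_1,q_3)>40\Delta$.
Then $g>19\Delta$.
Along a $q_1$--$q_3$ path in $Q$ we find a node $q_2$ with $18\Delta<d(q_1,q_2)\le19\Delta$.
The nodes $q_1,q_2,q_3$ have pairwise distances greater than $18\Delta$.
Follow a shortest path from $q_i$ to $o$, and let $m_i$ be its first node with $f(m_i)\le g-3\Delta$.
Let $T_i^+$ be the part from $q_i$ to $m_i$, and $T_i^-$ the part from $m_i$ to $o$.
Then $f>g-4\Delta$ on $T_i^+$ and $f\le g-3\Delta$ on $T_i^-$.

We claim that for $i\ne j$, no node $p$ of $Q\cup T_i^+$ touches a node $p'$ of $T_j^-$.
For $p\in Q$ this holds because $f(p)-f(p')>3\Delta$.
If $p\in T_i^+$ touches $p'$, then $f(p')>g-7\Delta$.
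Thus $d(q_i,p)\le f(q_i)-f(p)+y(p)<6\Delta$, and similarly $d(q_j,p')<9\Delta$.
This gives $d(q_i,q_j)<6\Delta+3\Delta+9\Delta=18\Delta$, a contradiction.

Map the sides of $K_{2,3}$ to $q_1,o$ and $m_1,m_2,m_3$.
Join $q_1$ to $m_i$ by a path in $Q\cup T_i^+$, and $o$ to $m_i$ by $T_i^-$.
By the claim this is an induced almost-embedding in $\Gamma^+$, contradicting Lemma~\ref{lem:almost}.
\end{proof}

\subsection{Representing components by marked vertices}\label{sec:mark}
In this subsection, $Z$ is an induced cycle of length $0$ in a graph $J$ with lengths $x$, and $B$ is a planar component of $J-Z$.
For $u,v\in B$ write $d(u,v)=d_B(u,v)$.
For $a\in N_Z(B)$, let $d(v,a)$ be the minimum of $d(v,u)$ over the neighbors $u\in B$ of $a$.
Put
\[A(v,s)=\{a\in N_Z(B):d(v,a)\le s\}.\]
For $i\in\{2,3\}$, let $\rho_i(v)$ be the least $s$ with $|A(v,s)|\ge i$.
If $|N_Z(B)|<i$, then $\rho_i=\infty$ on all of $B$.
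Note that $x(v)\le\rho_i(v)$ and $\rho_i(v)\le d(v,u)+\rho_i(u)$.
Also $\rho_i(v)\le d(v,u)+\rho_i(u')$ for every neighbor $u'\in B$ of $u$.

\begin{lemma}\label{lem:mark}
For $i\in\{2,3\}$, one can sample in polynomial time a set $M_i\subseteq V(B)$ such that
\begin{enumerate}
\item $M_i=\emptyset$ if $\rho_i=\infty$, and otherwise $\rho_i(v)\cdot\Pr[v\in M_i]=\OO(x(v))$ for all $v$, and
\item $d(u,v)<\rho_i(v)/2$ whenever $u$ and $v$ are in the same component of $B-M_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\rho=\rho_i$ and assume that it is finite.
For an integer $j$, let $S_j$ be a set sampled by Lemma~\ref{lem:kpr} with $\Delta=2^j$.
Put $v$ in $M_i$ if $x(v)\ge\rho(v)/4$, or if $v\in S_j$ for some $j$ with $\rho(v)/16\le2^j\le\rho(v)$.
At most five values of $j$ are relevant to each vertex.
This gives the running time and the first property.

Let $K$ be a component of $B-M_i$ and let $v\in K$.
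Then $\rho(v)>0$, so we can choose $j$ with $\rho(v)/8<2^j\le\rho(v)/4$.
As $v\notin M_i$, it lies in a component $C$ of $B-S_j$.
We show that $K\subseteq C$, which gives the second property.
Let $u\in K\cap C$, and let $u'\in K$ be adjacent to $u$.
We have $d(u,v)\le\rho(v)/4$ and $x(u')<\rho(u')/4$.
The inequalities
\[\rho(v)\le d(v,u)+\rho(u')\qquad\text{and}\qquad\rho(u')\le x(u')+d(u,v)+\rho(v)\]
therefore give $\frac34\rho(v)\le\rho(u')\le\frac53\rho(v)$.
Hence $\rho(u')/16\le2^j\le\rho(u')$.
As $u'\notin M_i$, it follows that $u'\notin S_j$, and so $u'\in C$.
\end{proof}

For every $i\in\{2,3\}$ and $u\in M_i$, create a node $p=(u,i)$ with
\[A(p)=A(u,4\rho_i(u))\qquad\text{and}\qquad y(p)=\rho_i(u).\]
We say that $p$ is \emph{based} at $u$.

\begin{lemma}\label{lem:chain}
Let $K$ be a connected induced subgraph of $B$ with $|N_Z(K)|\ge2$.
There is a sequence $p_1,\dots,p_t$ of nodes based in $K$ such that $N_Z(K)\subseteq\bigcup_jA(p_j)$, and every $A(p_j)$ with $j>1$ shares at least three vertices with some $A(p_{j'})$ with $j'<j$.
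\end{lemma}
\begin{proof}
Suppose first that $K$ avoids $M_3$.
By Lemma~\ref{lem:mark}, $d(v,a)<\rho_3(v)$ for all $v\in K$ and $a\in N_Z(K)$.
So $N_Z(K)$ consists of two vertices $a,b$, and $\rho_2(v)=\max(d(v,a),d(v,b))$ for all $v\in K$.
If $K$ also avoided $M_2$, both of these distances would be less than $\rho_2(v)/2$, which is impossible.
Hence $K$ contains some $u\in M_2$, and the single node $(u,2)$ suffices.

Now suppose that $K$ meets $M_3$.
We use all nodes $(u,3)$ with $u\in K\cap M_3$.
For $v\in K$, the set $A_v=A(v,\rho_3(v))$ has at least three vertices and contains all neighbors of $v$ on $Z$.

Let $C$ be a component of $K-M_3$, and let $u\in K\cap M_3$ have a neighbor $v_0\in C$.
For every $v\in C$ we have $\rho_3(v)\le d(v,v_0)+\rho_3(u)\le\rho_3(v)/2+\rho_3(u)$, so $\rho_3(v)\le2\rho_3(u)$.
Therefore every $a\in A_v$ satisfies
\[d(u,a)\le x(u)+d(v_0,v)+d(v,a)\le4\rho_3(u).\]
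That is, $A_v$ is contained in the set of the node $(u,3)$.
The same is true of $A_v$ for $v=u$, so the sets of the chosen nodes cover $N_Z(K)$.

It also follows that if $u,u'\in K\cap M_3$ have neighbors in a common component $C$, then the sets of their nodes share three vertices.
This holds as well if $u$ and $u'$ are adjacent: assuming $\rho_3(u')\le\rho_3(u)$, both sets contain $A_{u'}$.
Since $K$ is connected, the chosen nodes can be ordered as required.
\end{proof}

\subsection{Assigning sides}
\begin{lemma}\label{lem:cycle}
Let $Z$ be an induced cycle of length $0$ in a graph $J$ with lengths $x$.
Suppose that $J[V(Z)\cup V(B)]$ is planar for every component $B$ of $J-Z$.
In randomized polynomial time one can find either an obstruction or a planarizing set $X$ of $J$, so that $\Pr[v\in X]=\OO(x(v))$ for all $v$.
\end{lemma}
\begin{proof}
Create the nodes of Section~\ref{sec:mark} for every component of $J-Z$, and let $\Gamma$ be the overlap graph of all of them.
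Call an edge of $\Gamma$ \emph{odd} if its ends are based in different components of $J-Z$, and \emph{even} otherwise.

\begin{claim}\label{cl:walk}
Consider a closed walk in $\Gamma$ that uses an odd number of odd edges, and whose nodes have total length $\ell$, counted with multiplicity.
From it one can construct a non-planar subgraph of $J$ of length at most $24\ell$.
\end{claim}
\begin{proof}
Let $pq$ be an edge of the walk.
Choose at most three vertices from each of $A(p)$ and $A(q)$ that witness the overlap.
Join the base of $p$ to its chosen vertices by shortest paths through its component, each of length at most $4y(p)$, and do the same for $q$.
Let $J'$ be the union of $Z$ and these paths over all edges of the walk.
Each occurrence of a node is incident to two edges of the walk, so $x(J')\le24\ell$.

Suppose that $J'$ has a planar drawing.
For an edge $pq$ of the walk, the paths chosen for it form, outside $Z$, two connected subgraphs $Y_p$ and $Y_q$.
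They contain the two bases and have overlapping neighborhoods on $Z$.
If $pq$ is odd, then $Y_p$ and $Y_q$ are disjoint, so the bases are on different sides of $Z$ by Proposition~\ref{pro:bridges}.
If $pq$ is even, then $Y_p$ and $Y_q$ lie in one component $B$.
A planar drawing of $J[V(Z)\cup V(B)]$ has all of $B$ on one side of $Z$, so the same proposition shows that $Y_p$ and $Y_q$ intersect.
Hence the bases are on the same side in the drawing of $J'$.
The closed walk thus changes sides an odd number of times, a contradiction.
\end{proof}

Apply Lemma~\ref{lem:chop} with $\Delta=1/4000$ to get a set $D$.
In each component $Q$ of $\Gamma-D$ fix a node, and join it to every $q\in Q$ by a shortest path in $\Gamma$.
Color $q$ by the parity of the number of odd edges on this path.
Suppose that some odd edge of $Q$ has ends of the same color, or some even edge has ends of different colors.
Then we have a closed walk as in Claim~\ref{cl:walk} with $\ell\le80\Delta$.
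As $24\cdot80\Delta<1/2$, we output an obstruction.

Otherwise let $X$ be the set of bases of the nodes in $D$.
A node $(v,i)$ exists and lies in $D$ with probability at most $\Pr[v\in M_i]\cdot\rho_i(v)/\Delta$, so $\Pr[v\in X]=\OO(x(v))$.

It remains to show that $J-X$ is planar.
Let $K$ be a component of $J-Z-X$ with $|N_Z(K)|\ge2$.
The nodes of its sequence from Lemma~\ref{lem:chain} are not in $D$, and they are connected by even edges.
So they have one color, which we give to $K$.
Color the other components arbitrarily.

Let $K$ and $K'$ be distinct components with overlapping neighborhoods on $Z$.
They lie in different components of $J-Z$, by the argument used for even edges above.
Suppose that no node in the sequence of $K$ is adjacent to a node in the sequence of $K'$.
Applying Lemma~\ref{lem:union} along the first sequence, the union of its sets overlaps no set of the second sequence.
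Applying it along the second sequence, the two unions do not overlap.
This is impossible, since they contain $N_Z(K)$ and $N_Z(K')$.
So an odd edge of $\Gamma-D$ joins the two sequences, and $K$ and $K'$ have different colors.
Proposition~\ref{pro:bridges} now shows that $J-X$ is planar.
\end{proof}

\begin{theorem}\label{thm:glue}
Let $F$ be a frame of length $0$ in a subdivided graph $J$ with lengths $x$.
Suppose that for every component $B$ of $J-F$ there is a rim $Z$ of $F$ such that $N_F(B)\subseteq V(Z)$ and $J[V(Z)\cup V(B)]$ is planar.
In randomized polynomial time one can find either an obstruction or a planarizing set $X$ of $J$, so that $\Pr[v\in X]=\OO(x(v))$ for all $v$.
\end{theorem}
\begin{proof}
If $F$ is a small clique, then $J$ is planar.
Otherwise we may assume that all the rims are cycles, since a small clique in $F$ extends to a cycle of $F$ and this preserves planarity.
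The frame has at most three cycles, and they are induced in $J$.

Start with the planar graph $J'=F$ and process the cycles $Z$ of $F$ one at a time.
Add to $J'$ all components whose rim is $Z$.
They have no neighbors in $F-Z$, so in the enlarged graph every component outside $Z$ is either newly added or a component of the old $J'-Z$.
In both cases it is planar together with $Z$.
Apply Lemma~\ref{lem:cycle} to make $J'$ planar again.
No vertex of $F$ is deleted, because $F$ has length $0$.
The union of the at most three deleted sets is the required set $X$.
\end{proof}

\section{Approximation Algorithm}\label{sec:alg}
We now combine the two previous sections into a rounding algorithm, and then derive the main results from it.

\subsection{Rounding}
\begin{theorem}\label{thm:round}
There is a randomized algorithm that is given a graph $G$ with non-negative rational weights $w$ and lengths $x$, runs in expected polynomial time, and outputs either a non-planar subgraph of length less than $1$, or a planarizing set of weight $\OO(\alpha(x(G)))\cdot\vol(G)$.
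\end{theorem}
\begin{proof}
If $x(G)<1$, it suffices to test $G$ for planarity.
If $\vol(G)=0$, we delete the vertices of positive length, which have weight $0$, and test the rest.
Otherwise we scale the weights so that $\vol(G)=x(G)$, and then add $1$ to every weight.
We also subdivide every edge by a vertex of length $0$ and weight $1$.
Vertices of length $0$ will never be deleted.
We may thus assume that $G$ is subdivided, that $w\ge1$, and that $W=\vol(G)=2x(G)\ge2$.
Our goal is a planarizing set of weight $\OO(W\alpha(W))$.

\paragraph{The recursion.}
A call receives an induced subgraph $H$ of $G$, a set $P\subseteq V(H)$ of \emph{frozen} vertices, and a small clique or cycle $Z$ in $H[P]$.
Its \emph{working length} $x_P$ is $0$ on $P$ and equals $x$ elsewhere.
Within the call, lengths, volumes, and obstructions refer to $x_P$ unless stated otherwise.
Let $W_H=\sum_{v\in V(H)}w(v)x_P(v)$.
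The call returns a planarizing set of $H$ that avoids $P$.
If any step finds an obstruction, the whole algorithm stops and outputs it.

The first call has depth $0$, with $H=G$ and with $P$ and $Z$ empty.
In every other call, $V(H)\setminus V(Z)$ will be compact, and if $Z$ is a cycle then this set will have at least two neighbors on $Z$.
A call proceeds as follows.

\begin{enumerate}
\item If $W_H\le1/2$, then $x_P(H)\le1/2$. Return $\emptyset$ if $H$ is planar; otherwise $H$ is an obstruction.
\item Choose a frame $F$ according to the depth modulo $3$.
\begin{itemize}
\item At depth $0$, use Theorem~\ref{thm:frame} with $\mu(v)=w(v)x_P(v)$.
\item At depth $1$, use Theorem~\ref{thm:frame} with $\mu=x$ on $P$ and $\mu=0$ elsewhere.
\item At depth $2$, let $F=Z$ if $Z$ is a small clique. Otherwise let $F=Z\cup R$, where $R$ is given by Lemma~\ref{lem:ear} with $B=V(H)\setminus V(Z)$ and $\lambda=x$.
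\end{itemize}
In every case $x_P(F)\le10\delta$.
\item Apply Lemma~\ref{lem:grow} to $H-F$ with the bound $W_H$, obtaining sets $U_i$ and $S_i$.
\item For every non-empty $U_i$, choose a rim $Z_i$ of $F$ containing $N_F(U_i)$ by the first rule that applies.
\begin{itemize}
\item If $|N_F(U_i)|\le1$, let $Z_i$ be the small clique on this set.
\item If $F$ is not a theta, let $Z_i=F$.
\item If the depth is $2$ modulo $3$, let $Z_i=Q\cup R$, where $Q$ is given by Lemma~\ref{lem:ear} for $B'=U_i$.
\item Otherwise obtain $Z_i$ by dropping a branch whose interior has no neighbor in $U_i$. If there is no such branch, then $F$ and two paths in the compact set $U_i$ give an obstruction of length at most $12\delta$.
\end{itemize}
\item For every non-empty $U_i$, recurse on $H[U_i\cup V(Z_i)]$ with the frozen set $(P\cap U_i)\cup V(Z_i)$ and the subgraph $Z_i$. Let $X_i\subseteq U_i$ be the result.
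\item Delete all the sets $S_i$ and $X_i$. Apply Theorem~\ref{thm:glue} to the remaining graph, the frame $F$, and the lengths $x_{P\cup V(F)}$. Return its output together with all the sets $S_i$ and $X_i$.
\end{enumerate}

In Step 6, every component outside $F$ lies in some $U_i\setminus X_i$, so it is planar together with the rim $Z_i$.
Hence Theorem~\ref{thm:glue} applies, and the returned set is planarizing.
All deleted vertices have positive working length, so they are not frozen.

\begin{claim}
In every call, $x(P\cup V(F))<1/2$, where $F$ is taken to be empty if the call ends in Step 1.
\end{claim}
\begin{proof}
Let $\ell=10\delta$.
The unfrozen vertices of a frame have total $x$-length at most $\ell$.
So $x(P)$ grows by at most $\ell$ per level, and every frozen vertex $v$ has $x(v)\le\ell$.

Consider a call with $x(P)=p$ whose depth is divisible by $3$.
Its children have $x(P)\le p+\ell$, and its grandchildren have $x(P)\le p+2\ell$.
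In a child, the sets $U_i$ lie in balls of radius $r$ and hence are not heavy.
So a grandchild also satisfies $x(P\setminus V(Z))\le(p+\ell)/2$.

Now fix such a grandchild, and consider the frozen set of one of its own children.
From $Z$, this set contains at most two vertices and a path of $x$-length at most $\frac23x(Z)$.
Its other vertices lie in $P\setminus V(Z)$, or are unfrozen vertices of $R$.
Its $x$-length is therefore at most
\[x(P\setminus V(Z))+\tfrac23x(Z)+2\ell+\delta
=\tfrac23x(P)+\tfrac13x(P\setminus V(Z))+2\ell+\delta
\le\tfrac56p+4\ell.\]
By induction, $x(P)\le24\ell$ at all depths divisible by $3$.
Hence $x(P\cup V(F))\le27\ell<1/2$ in every call.
\end{proof}

By the claim, any obstruction found by the algorithm has $x$-length less than $1$, as required.

\paragraph{Running time.}
The number $W_H$ never increases from a call to its child, and it at least halves after every depth divisible by $3$.
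So the recursion has depth $h=\OO(\log W)$.
The calls at one depth have disjoint sets of unfrozen vertices, and a call without unfrozen vertices ends in Step 1.
Hence there are polynomially many calls.

\paragraph{Weight.}
Step 6 deletes expected weight $\OO(W_H)$.
This sums to $\OO(W)$ at each depth, and to $\OO(W\log W)$ in total.

For Step 3, we distribute the weight of each non-empty $S_i$ over the unfrozen vertices of $U_i\cup S_i$, in proportion to their volumes.
By Lemma~\ref{lem:grow}, a vertex $u$ receives at most
\[\kappa(W)\cdot w(u)x(u)\cdot\bigl(1+\ln(W_H/v_i)\bigr).\]
Fix $u$, and let $t$ be the last depth at which it receives a positive charge.
For $j\le t$, let $W^{(j)}$ and $v^{(j)}$ be the values of $W_H$ and $v_i$ that belong to $u$ at depth $j$.
We have $v^{(j)}\le W^{(j)}$, and $W^{(j+1)}\le v^{(j)}$ for $j<t$.
Also $v^{(t)}\ge r/2$.
Therefore
\[\sum_{j=0}^{t}\bigl(1+\ln(W^{(j)}/v^{(j)})\bigr)\le h+1+\ln(2W/r)=\OO(\log W).\]
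Summing over $u$, the sets $S_i$ have total weight $\OO(\kappa(W)\,W\log W)=\OO(W\alpha(W))$.

The expected weight of the output is thus $\OO(W\alpha(W))$.
We repeat the algorithm until it returns an obstruction or a set of at most twice this bound.
By Markov's inequality, the expected number of attempts is at most two.
\end{proof}

\subsection{Finding the lengths}
We find suitable lengths by the standard multiplicative weights method (see~\cite{GK07}).

\begin{lemma}\label{lem:mwu}
Given an $n$-vertex graph $G$ with positive weights $w$ and a number $k>0$, one can find in expected polynomial time either a fractional packing of value $k/3$, or a planarizing set of weight $\OO(k\,\alpha(n))$.
If $w\ge1$, the set also has weight $\OO(k\,\alpha(k))$.
\end{lemma}
\begin{proof}
Let $\eta=k/n$.
Delete all vertices of weight less than $\eta$, at a total cost of at most $k$, and call the remaining graph $G'$.
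We may assume that $G'$ is not planar.
Set $z(v)=1$ for all its vertices, and perform $T=\lceil n\log n\rceil$ rounds.
In each round, apply Theorem~\ref{thm:round} to $G'$ with
\[x(v)=\min\Bigl(1,\ \frac{k\,z(v)}{w(v)\,z(G')}\Bigr).\]
The volume is at most $k$.
The total length is at most $n$, and it is at most $k$ if $w\ge1$.
So we are done if a planarizing set is returned.

Otherwise we get a non-planar subgraph $N$ with $x(N)<1$, and we multiply $z(v)$ by $1+\eta/w(v)$ for all $v\in V(N)$.
No vertex of $N$ has length $1$, so $z(G')$ increases by $(\eta/k)\,x(N)\,z(G')\le z(G')/n$.

Suppose that all $T$ rounds return subgraphs, and that $v$ lies in $c_v$ of them.
Since $1+s\ge2^s$ for $s\in[0,1]$, at the end we have
\[2^{c_v\eta/w(v)}\le z(v)\le n\,e^{T/n}\le2^{3T/n}.\]
Hence $c_v\le3Tw(v)/k$.
Giving each of the $T$ subgraphs the value $k/(3T)$ yields a fractional packing of value $k/3$.
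\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Delete the vertices of weight $0$.
If the rest is planar, we are done.
Otherwise let $w_0$ be the least remaining weight.
The remaining graph itself, with value $w_0$, is a fractional packing.
Apply Lemma~\ref{lem:mwu} with $k=2w_0,4w_0,8w_0,\dots$ until it returns a planarizing set.
This happens at the latest when $k/3>w(G)$, so the number of applications is polynomial in the input size.
The set has weight $\OO(k\,\alpha(n))$, and the last packing found has value at least $k/6$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:edge}]
Subdivide every edge by a vertex that has the weight of that edge.
Give every original vertex the total weight of its incident edges.
A solution of the edge problem gives a planarizing set of the same weight.
Conversely, a planarizing set gives a solution of the edge problem of no greater weight, by replacing each original vertex in it with its incident edges.
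Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
With unit weights, the algorithm of Theorem~\ref{thm:main} stops with $k\le6\nu^*(G)$ and returns a set of size $\OO(k\,\alpha(k))$.
This proves the upper bound.

For the lower bound, let $G$ be a cubic graph with $n$ vertices and girth $\Omega(\log n)$, where $n$ is large~\cite{ES63}.
Every non-planar subgraph contains a cycle, so $\nu^*(G)=\OO(n/\log n)$.
A planar graph with at most $n$ vertices and girth at least $10$ has at most $5n/4$ edges.
A planarizing set $X$ therefore satisfies $3n/2-3|X|\le5n/4$.
Hence $\tau(G)\ge n/12\ge\Omega(\nu^*(G)\log\nu^*(G))$.
By the upper bound, $\nu^*(G)$ tends to infinity with $n$.
\end{proof}

\section{Conclusion}\label{sec:concl}
Weighted vertex and edge planarization can be approximated within $\OO(\log n\log\log n)$ in randomized polynomial time.
The integrality gap of the natural linear program is at least $\Omega(\log n)$, so a ratio of $o(\log n)$ would need a stronger lower bound on the optimum.
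Our results do not decide whether a constant ratio is possible.

The factor $\log\log n$ arises only in Lemma~\ref{lem:grow}, which makes no use of planarity.
We ask whether $\tau(G)=\OO(\nu^*(G)\log\nu^*(G))$, and whether a near-linear bound holds with half-integral packings in place of fractional ones.

It would also be interesting to extend the algorithm to other families of non-planar forbidden minors.
The main obstacle is the gluing step.
It relies on the fact that, relative to a cycle, planarity is a $2$-coloring problem with pairwise constraints, and we know of no substitute for this in general.

\end{document}
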